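\documentclass[cleveref,thm-restate]{lipics-v2021}
\hideLIPIcs
\nolinenumbers

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\tO}{\tilde{\mathcal{O}}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\Lup}{\ensuremath{(\mathrm{L}^{\up})}}
\newcommand{\Ldn}{\ensuremath{(\mathrm{L}^{\dn})}}
\newcommand{\Rup}{\ensuremath{(\mathrm{R}^{\up})}}
\newcommand{\Rdn}{\ensuremath{(\mathrm{R}^{\dn})}}

\title{Optimal Polygonal Curve Simplification in Near-Linear Time}
\author{Claude}{}{}{}{}
\date{Autonomous unpublished manuscript}
\authorrunning{Claude}
\Copyright{Claude}

\begin{document}
\maketitle

\begin{abstract}
Given a polygonal curve with $n$ vertices and a tolerance $\delta$, the simplification problem asks for a smallest subsequence of the vertices such that every skipped vertex lies within distance $\delta$ of the segment that replaces it. In the Euclidean plane the problem can be solved in quadratic time (Chan and Chin, 1996). For the $L_1$ and uniform errors, Agarwal and Varadarajan~(2000) achieved $\bigO(n^{4/3+\gamma})$ time for any $\gamma>0$. Whether near-linear time is possible is Problem~24 of The Open Problems Project.

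We show that it is. Our algorithm is exact and deterministic, takes $n\log^{\bigO(1)}n$ time on arbitrary planar curves, and handles the Euclidean norm, every fixed polygonal norm, and the uniform error. It places anchors on a separator that all candidate segments cross, an idea that we adapt from work on the geodesic Fr\'echet distance. We also give a near-linear time algorithm for every fixed dimension, under the Hausdorff or the Fr\'echet error, that uses at most the optimal number of vertices and exceeds the tolerance by a factor of at most $1+\eps$.
\end{abstract}

\section{Introduction}

Curve simplification is a basic operation in cartography, graphics, and trajectory analysis. In the standard formulation, due to Imai and Iri~\cite{II88}, we may replace a subcurve by the segment between its first and last vertex if this \emph{shortcut} has error at most $\delta$. The goal is to keep as few of the $n$ vertices as possible. This is a shortest path problem in the graph of permitted shortcuts, which can have $\Theta(n^2)$ edges.

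For the Hausdorff error in the Euclidean plane, Melkman and O'Rourke~\cite{MO88} gave an $\bigO(n^2\log n)$-time algorithm, which Chan and Chin~\cite{CC96} improved to $\bigO(n^2)$. To our knowledge, no strongly subquadratic algorithm is known for general curves. Agarwal and Varadarajan~\cite{AV00} obtained $\bigO(n^{4/3+\gamma})$ time, for any $\gamma>0$, for two other errors: the Hausdorff error under the $L_1$ norm, and the uniform (vertical) error of $x$-monotone curves. They cover the shortcut graph by complete bipartite graphs, using divide and conquer and range searching. The question whether an optimal simplification can be found in near-linear time is Problem~24 of The Open Problems Project~\cite{TOPP}.

The known near-linear time algorithms give weaker guarantees. The heuristic of Douglas and Peucker~\cite{DP73} does not bound the size of its output in terms of the optimum. Agarwal, Har-Peled, Mustafa, and Wang~\cite{AHMW05} compute, in $\bigO(n\log n)$ time, a simplification with Fr\'echet error $2\delta$ that is no larger than the optimum for $\delta$. Their counterpart for the Hausdorff error requires an $x$-monotone planar curve. If the output vertices may lie anywhere, then Cheng, Huang, and Jiang~\cite{CHJ25} achieve Fr\'echet distance $(1+\eps)\delta$ with at most twice the optimal number of vertices.

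Exact algorithms for other settings take at least quadratic time. For the Fr\'echet error, Godau~\cite{God91} gave a cubic-time algorithm, and Storandt and Zink~\cite{SZ22} a near-quadratic one in the plane. Barequet~\textit{et~al.}~\cite{BCDGS02} solve the Hausdorff version in $\R^3$ in $\bigO(n^2\log n)$ time. The known conditional lower bounds~\cite{BC19,BBKMS16} need a dimension that grows with $n$. Measuring the error between the two curves as a whole, rather than per shortcut, leads to different problems~\cite{KLW20}, which we do not consider.

Our starting point is the algorithm of van der Horst, van Kreveld, Ophelders, and Speckmann~\cite{HKOS25} for the geodesic Fr\'echet distance between two curves that bound a simple polygon. They find a separator that all relevant geodesics cross, and route the geodesics through \emph{anchors} on it. The two sides of the separator then interact only through a one-dimensional problem, which they solve using prefix-minima. We apply this idea to shortcuts instead of geodesics.

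\subparagraph*{Organization and results.}
We compute an optimal simplification of any planar curve in $n\log^{\bigO(1)}n$ time (\cref{thm:exact}). This holds for the Hausdorff error under the Euclidean norm or a fixed polygonal norm, and for the uniform error, and it improves on both~\cite{CC96} and~\cite{AV00}. \Cref{sec:outline} outlines the algorithm. \Cref{sec:reduce} reduces the validity of a shortcut to a single one-sided condition. Unlike in~\cite{HKOS25}, the anchors that we use there depend on the input and cause no loss of accuracy. \Cref{sec:single} handles the remaining condition.

In \cref{sec:approx} we use evenly spaced anchors, as in~\cite{HKOS25}, to treat every fixed dimension and also the Fr\'echet error. The result is a near-linear time algorithm that replaces the factor $2$ of~\cite{AHMW05} by $1+\eps$ (\cref{thm:approx}).

\subparagraph*{Preliminaries.}
A curve $P$ is given by its vertices $p_1,\dots,p_n\in\R^d$. For $i<j$, the \emph{shortcut} $(i,j)$ is the segment from $p_i$ to $p_j$. Its \emph{Hausdorff error} is the largest distance from one of $p_i,\dots,p_j$ to this segment. Its \emph{Fr\'echet error} is its Fr\'echet distance to the subcurve $p_i,\dots,p_j$. A \emph{simplification} is an increasing sequence of indices from $1$ to $n$, and its error is the largest error of a shortcut between consecutive indices.

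In the plane we write $p_k=(x_k,y_k)$. Let $K$ be the unit disk, a fixed convex polygon that is symmetric about the origin, or the segment $\{0\}\times[-1,1]$. The \emph{ball} of $p_k$ is $D_k=p_k+\delta K$. A shortcut $(i,j)$ is \emph{valid} if it meets all of $D_i,\dots,D_j$. For the first two choices of $K$, this means that its Hausdorff error in the corresponding norm is at most $\delta$. For the third choice and $x_1<\dots<x_n$, it means that its \emph{uniform error} is at most $\delta$.

We work on a real RAM that can solve polynomial equations of constant degree. \Cref{sec:approx} also uses the floor function and logarithms. We make no general position assumptions. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$.

\section{Algorithmic outline}
\label{sec:outline}

The goal of this section and the next two is the following theorem.

\begin{restatable}{theorem}{exactthm}\label{thm:exact}
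Given a planar curve with $n$ vertices and $\delta\geq0$, we can compute a smallest simplification that uses only valid shortcuts in $n\log^{\bigO(1)}n$ time, deterministically.
\end{restatable}

Let $w(j)$ be the smallest number of valid shortcuts that lead from $1$ to $j$. We start with $w(1)=0$ and tentative values $\infty$ elsewhere, and recurse on intervals of indices. We split an interval after its middle index $m$ and process its first half, which makes the values there final. We then \emph{propagate}: for each $j$ in the second half, we find an $i$ of least weight $w(i)$ in the first half such that $(i,j)$ is valid, and we update $w(j)$ and its predecessor. Finally we process the second half.

Every pair $i<j$ is considered in exactly one propagation step, after $w(i)$ has become final. Hence the recursion finds a shortest path. It suffices to carry out a propagation step on $N$ indices in $\tO(N)$ time.

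\subparagraph*{Blocks.}
Fix a propagation step. A \emph{block} is a set of pairs $I\times J$, with $I$ in the first half and $J$ in the second. Its \emph{size} is $|I|+|J|$. A \emph{comparison} is a condition $u(i)\leq v(j)$ or $u(i)<v(j)$, where the key $u(i)$ depends only on $i$ and the key $v(j)$ only on $j$. We use the following standard fact throughout.

\begin{lemma}\label{lem:split}
Given a block of size $N$ and the keys of a comparison, we can partition the block in $\bigO(N\log N)$ time into blocks of total size $\bigO(N\log N)$, such that in each of them the comparison holds for all pairs or for none.
\end{lemma}
\begin{proof}
Sort $I\cup J$ by key, breaking ties so that the comparison holds exactly if $i$ precedes $j$. Build a balanced binary tree on this order. Each inner node gives two blocks, which pair the elements of $I$ below one child with the elements of $J$ below the other. We omit empty blocks.
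\end{proof}

We call this \emph{splitting} on the comparison. We split a constant number of times in succession, so the total size stays $\tO(N)$. The keys may depend on the block that is being split.

\subparagraph*{Four conditions.}
Write $L_i=\{i,\dots,m\}$ and $R_j=\{m+1,\dots,j\}$. Our algorithm rests on the fact that the sets $L_i$ are nested, as are the sets $R_j$.

Every shortcut with distinct endpoints points strictly to the right after one of four rotations by a multiple of $90^\circ$. We treat each rotation separately and split on $x_i<x_j$. \emph{From now on, all pairs of a block satisfy $x_i<x_j$.} We return to coinciding endpoints in \cref{sub:exact}.

Let $D_k^\up$ be the set of points in or vertically above $D_k$, and $D_k^\dn$ the set of points in or vertically below it. These closed sets cover a vertical strip and intersect in $D_k$. So a segment meets $D_k$ exactly if it meets both. A shortcut $(i,j)$ is therefore valid exactly if it satisfies the following four conditions.
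\begin{center}
\begin{tabular}{ll}
\Lup\ It meets $D_k^\up$ for all $k\in L_i$. \qquad & \Rup\ It meets $D_k^\up$ for all $k\in R_j$.\\[2pt]
\Ldn\ It meets $D_k^\dn$ for all $k\in L_i$. & \Rdn\ It meets $D_k^\dn$ for all $k\in R_j$.
\end{tabular}
\end{center}
Reflecting the $y$-coordinate exchanges $\up$ and $\dn$. Reflecting the $x$-coordinate and reversing the curve exchanges L and R. Our proofs only use that $K$ is compact, convex, symmetric about the origin, and of constant description complexity. Each statement about \Lup\ thus has three symmetric versions.

Testing several geometric conditions at once normally calls for simplex range searching, which causes the exponent $4/3$ in~\cite{AV00}. We avoid this by showing that comparisons dispose of three of the four conditions. Anchors on a separator remove one L-condition and one R-condition (\cref{sub:anchors}). A common reference slope removes a third condition (\cref{sub:slopes}). For the last one, the best partner of an index moves monotonically, so that we can search for all partners at once (\cref{sec:single}).

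\section{Reducing four conditions to one}
\label{sec:reduce}

\subsection{Queries on the balls}

The lower boundary of $\delta K$ is the graph of a convex function $f$ on an interval $[-r,r]$. We set $f=+\infty$ elsewhere. Then $D_k^\up$ is the epigraph of $f_k(x)=y_k+f(x-x_k)$. Convexity of $f$ gives:
\begin{equation}\label{eq:mono}
\text{if $x_k\leq x_l$, then $f_k-f_l$ is non-decreasing on the interval where both are finite.}
\end{equation}
For each slope $s$, fix a minimizer $\zeta(s)\in[-r,r]$ of $f(x)-sx$, say the leftmost one. Put $z_k(s)=x_k+\zeta(s)$. If $\ell$ is a linear function of slope $s$, then $f_k-\ell$ is non-increasing up to $z_k(s)$ and non-decreasing afterwards.

A \emph{range} is the set of indices $k$ for which $k$ lies in one given interval and $x_k$ in another. The following data structure is routine; see~\cite{DMSW06} for related queries on subcurves.

\begin{lemma}\label{lem:queries}
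After $\tO(n)$ preprocessing time, we can answer the following queries for any range $Q$ in $\tO(1)$ time.
\begin{enumerate}[(a)]
\item Given $x$, report $\max_{k\in Q}f_k(x)$.
\item Given a point $q$, report the largest $k\in Q$ with $q\notin D_k^\up$, if there is one.
\item Decide whether a given non-vertical segment meets $D_k^\up$ for all $k\in Q$.
\item Given a point $q$ and an abscissa $X$ to its right, report the infimum of the slopes for which the segment from $q$ to the line $x=X$ meets $D_k^\up$ for all $k\in Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a two-level range tree on the pairs $(k,x_k)$. Each canonical subset stores the convex hull of its vertices and the upper envelope of its functions $f_k$. The envelope is $+\infty$ outside the common domain of these functions, and has linear complexity inside it by~\eqref{eq:mono}. Query~(a) takes a binary search in each of $\bigO(\log^2n)$ envelopes. Query~(b) is a binary search on $k$ using~(a).

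For~(c), let the segment have slope $s$, left endpoint $a$, and right endpoint $b$. It meets $D_k^\up$ exactly if its point with abscissa closest to $z_k(s)$ lies in $D_k^\up$. This divides $Q$ into three ranges. If $z_k(s)<x_a$ we test $a$, and if $z_k(s)>x_b$ we test $b$, both using~(a). For the other indices the condition reads
\[
y_k-sx_k\;\leq\; y_a-sx_a-f(\zeta(s))+s\zeta(s),
\]
which we test with extreme point queries on the hulls.

In~(d), the answer to~(c) is monotone in the slope. Every branch of the algorithm for~(c) depends on the slope through a semialgebraic condition of constant complexity. Parametric search~\cite{Meg79} therefore finds the threshold with a query time that is at most the square of that of~(c).
\end{proof}

\subsection{Anchors on a separator}
\label{sub:anchors}

For $X>x_i$, the \emph{window} of $i$ on the line $x=X$ is the set of heights $h$ for which the segment from $p_i$ to $(X,h)$ meets all balls of $L_i$. Raising $h$ preserves intersections with the sets $D_k^\up$, and lowering $h$ preserves those with the sets $D_k^\dn$. So the window is a closed interval $[h_i^-,h_i^+]$, possibly empty or unbounded. Here $h_i^-$ is determined by the sets $D_k^\up$ and $h_i^+$ by the sets $D_k^\dn$. \Cref{lem:queries}(d) computes both.

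If the window is non-empty and bounded, let $\ell_i^-$ and $\ell_i^+$ be the lines from $p_i$ through its endpoints, and let $\sigma_i^-\leq\sigma_i^+$ be their slopes. The key observation is that disjoint windows diverge.

\begin{lemma}\label{lem:diverge}
Suppose $i$ and $i'$ have non-empty bounded windows on the line $x=X$. If $h_{i'}^+<h_i^-$, then $\sigma_{i'}^+<\sigma_i^-$.
\end{lemma}
\begin{proof}
Let $k\in L_i$ be an index that determines $h_i^-$. That is, the segment from $p_i$ to $(X,h_i^-)$ meets $D_k^\up$ in some point $q$, and every lower segment from $p_i$ to the line $x=X$ misses $D_k^\up$. In particular, $p_i\notin D_k^\up$.

We claim that no point $q'\in D_k^\up$ with abscissa at most $X$ lies strictly below $\ell_i^-$. If such a point were strictly right of $p_i$, then a slightly lower segment would still pass above it and meet $D_k^\up$. Otherwise, the segment $q'q\subseteq D_k^\up$ would contain $p_i$ or a point vertically below it, and hence $p_i\in D_k^\up$. Both are impossible.

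Now suppose that $\sigma_{i'}^+\geq\sigma_i^-$. Then $\ell_{i'}^+$ lies strictly below $\ell_i^-$ for all $x\leq X$. If $i'<i$, then $k\in L_{i'}$. By the claim, the segment from $p_{i'}$ to $(X,h_{i'}^+)$ misses $D_k$, although it ends in the window of $i'$. If $i<i'$, we apply the reflected claim to an index of $L_{i'}\subseteq L_i$ that determines $h_{i'}^+$. Its ball is missed by the segment from $p_i$ to $(X,h_i^-)$. Either case is a contradiction.
\end{proof}

This lets us place an anchor in every window, together with a ray, so that the rays do not cross.

\begin{lemma}\label{lem:anchors}
Given a block of size $N$, in $\tO(N)$ time we can discard some invalid pairs and partition the rest into blocks of total size $\tO(N)$. Each of these is labeled with one of \Lup\ and \Ldn, and all its pairs satisfy that condition.
\end{lemma}
\begin{proof}
Segments can be extended, so a window that is non-empty at one abscissa is non-empty at all larger ones. For each $i\in I$ we find, by binary search, the smallest abscissa $e_i\in\{x_j\mid j\in J\}$ at which its window is non-empty ($e_i=\infty$ if there is none). We split on $e_i\leq x_j$ and discard the pairs that fail.

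Let $I\times J$ be a resulting block and let $X=\min_{j\in J}x_j$. The line $x=X$ is our \emph{separator}. Every shortcut of the block reaches it, and every $i\in I$ has a non-empty window on it. If $h_i^-=-\infty$, then all pairs with this $i$ satisfy \Lup. If $h_i^+=\infty$, they satisfy \Ldn. We move these indices to two blocks of their own.

Sort the remaining indices by $\sigma_i^-$, and define the \emph{anchor} of $i$ as the point $(X,a_i)$ given by the suffix-minimum
\[
a_i=\min\{h_{i'}^+\mid \sigma_{i'}^-\geq\sigma_i^-\}.
\]
Taking $i'=i$ shows $a_i\leq h_i^+$. Moreover $a_i\geq h_i^-$, since $h_{i'}^+<h_i^-$ implies $\sigma_{i'}^-\leq\sigma_{i'}^+<\sigma_i^-$ by \cref{lem:diverge}. Let $\lambda_i$ be the rightward ray from the anchor with slope $\sigma_i^-$. It lies between $\ell_i^-$ and $\ell_i^+$.

If $p_j$ lies on or above $\lambda_i$, then the shortcut reaches the separator at height at least $h_i^-$, so it satisfies \Lup. Otherwise it does so at height at most $h_i^+$ and satisfies \Ldn.

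In the sorted order, both the anchors and the slopes of the rays are non-decreasing. The rays on or below $p_j$ therefore form a prefix of this order, whose length we find by binary search. Which of the two cases applies is thus a comparison between the position of $i$ and this length. We split on it.
\end{proof}

\subsection{A common reference slope}
\label{sub:slopes}

Let $\theta(i,j)$ be the slope of the shortcut $(i,j)$. Let $M$ be an upper bound on all values $|\theta(i,j)|$, such as the $y$-extent of $P$ divided by the smallest positive difference between two abscissae.

Let $\alpha_i$ be the least slope $s\geq-M$ for which the rightward ray from $p_i$ with slope $s$ meets $D_k^\up$ for all $k\in L_i$. We compute it by \cref{lem:queries}(d), with $X$ beyond all balls. If no such slope exists, then \Lup\ always fails and we discard $i$. Condition \Lup\ implies $\theta(i,j)\geq\alpha_i$. Symmetrically, \Rdn\ implies a lower bound on $\theta(i,j)$ that depends only on $j$. Conditions \Ldn\ and \Rup\ imply upper bounds that depend only on $i$ and only on $j$, respectively.

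A bound on the slope is not sufficient for the condition, since the shortcut may end before it reaches a ball. The next lemma identifies the balls for which this matters.

\begin{lemma}\label{lem:threshold}
Suppose the rightward ray from $p_i$ with slope $s$ meets $D_k^\up$. Let $b$ be a point on or above this ray with $x_b>x_i$. If $z_k(s)\leq x_b$, then the segment $p_ib$ meets $D_k^\up$. If $z_k(s)>x_b$, then it does so exactly if $b\in D_k^\up$.
\end{lemma}
\begin{proof}
Let $\ell$ and $\ell'$ be the linear functions that support the ray and the segment. Over $[x_i,\infty)$, the function $f_k-\ell$ is minimal at $\max\{x_i,z_k(s)\}$, and this minimum is at most $0$. If $z_k(s)\leq x_b$, this abscissa lies in $[x_i,x_b]$, where $\ell'\geq\ell$. So the segment meets $D_k^\up$.

If $z_k(s)>x_b$, then $f_k-\ell$ and $\ell-\ell'$ are both non-increasing on $[x_i,x_b]$. Their sum $f_k-\ell'$ is thus minimal at $x_b$.
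\end{proof}

Consider a block and a slope $s$ with $s\geq\alpha_i$ for all $i\in I$. Let $\tau(j)$ be the largest $k\leq m$ with $z_k(s)>x_j$ and $p_j\notin D_k^\up$, or $0$ if there is none. We compute it with \cref{lem:queries}(b). By \cref{lem:threshold},
\begin{equation}\label{eq:freeze}
\text{a pair with $\theta(i,j)\geq s$ satisfies \Lup\ exactly if $i>\tau(j)$.}
\end{equation}
The condition $\theta(i,j)\geq s$ is itself a comparison, namely $y_i-sx_i\leq y_j-sx_j$. So one slope that serves a whole block turns a condition into comparisons.

\begin{lemma}\label{lem:one}
Given a block of size $N$, in $\tO(N)$ time we can discard some invalid pairs and partition the rest into blocks of total size $\tO(N)$. Each of these is labeled with one of the four conditions, and all its pairs satisfy the other three.
\end{lemma}
\begin{proof}
We apply \cref{lem:anchors}, and then its symmetric version for the R-conditions to every resulting block. In each block, one L-condition and one R-condition remain. They imply two bounds on $\theta(i,j)$, one depending on $i$ and one on $j$. We split on the order of these two bounds. In each new block there is then a slope $s$ that weakly separates the bounds of $I$ from those of $J$.

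Suppose both are lower bounds. The larger one is at least $s$, so we split on $\theta(i,j)\geq s$ and discard the pairs that fail. On the other pairs, \eqref{eq:freeze} or a symmetric version turns the condition with the smaller bound into a comparison. Two upper bounds are handled symmetrically.

Suppose we have a lower and an upper bound. If the lower bound exceeds the upper bound, we discard the block. Otherwise $s$ lies between them, and we split on $\theta(i,j)\geq s$. Where this holds, the condition with the lower bound becomes a comparison. Where it fails, the condition with the upper bound does.

In all cases we finally split on the new comparison and discard the pairs that fail it.
\end{proof}

\section{Propagating through a single condition}
\label{sec:single}

We now consider a block and the condition \Lup. We call $i\in I$ and $j\in J$ \emph{partners} if $(i,j)$ satisfies it. We decide for every index, in $I$ as well as in $J$, whether it has a partner. Both directions are needed because the symmetry between L and R exchanges $I$ and $J$.

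\subsection{Lines and caps}

The points that can be reached from $p_i$ are bounded from below by a chain of arcs followed by a ray. This chain corresponds to the wavefront of~\cite{MO88,SZ22}. All chains together may have quadratic complexity, so we describe each one implicitly by a range.

Let $\ell_i$ be the line through $p_i$ with slope $\alpha_i$. Let $t_i$ be the largest abscissa $t\in\{x_j\mid j\in J\}$ for which the segment from $p_i$ to $(t,\ell_i(t))$ misses some $D_k^\up$ with $k\in L_i$. If there is none, we set $t_i=-\infty$. We find $t_i$ by binary search with \cref{lem:queries}(c). Define
\[
X_i=t_i-\zeta(\alpha_i)\qquad\text{and}\qquad Q_i=\{k\in L_i\mid x_k>X_i\}=\{k\in L_i\mid z_k(\alpha_i)>t_i\}.
\]

\begin{lemma}\label{lem:cap}
If $x_j>t_i$, then $i$ and $j$ are partners exactly if $p_j$ lies on or above $\ell_i$. If $x_j\leq t_i$, then $Q_i$ is non-empty, and $i$ and $j$ are partners exactly if $p_j\in D_k^\up$ for all $k\in Q_i$.
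\end{lemma}
\begin{proof}
Partners always have $p_j$ on or above $\ell_i$. If $x_j>t_i$, then the segment from $p_i$ to $(x_j,\ell_i(x_j))$ meets all sets $D_k^\up$ with $k\in L_i$, and so does every higher segment. This proves the first statement.

Let $x_j\leq t_i$, and write $z_k$ for $z_k(\alpha_i)$. Let $l\in L_i$ be such that the segment from $p_i$ to $(t_i,\ell_i(t_i))$ misses $D_l^\up$. By \cref{lem:threshold} we have $z_l>t_i$, so $l\in Q_i$. The function $f_l-\ell_i$ is positive at $t_i$ and non-increasing up to $z_l$. Hence
\begin{equation}\label{eq:above}
f_l(x)>\ell_i(x)\quad\text{for all }x\leq t_i .
\end{equation}

If $i$ and $j$ are partners, then \cref{lem:threshold} gives $p_j\in D_k^\up$ for all $k\in Q_i$, since $z_k>t_i\geq x_j$.

Conversely, suppose $p_j\in D_k^\up$ for all $k\in Q_i$. Then $y_j\geq f_l(x_j)$, so $p_j$ lies above $\ell_i$ by~\eqref{eq:above}. Let $k\in L_i\setminus Q_i$. If $z_k\leq x_j$, then the shortcut meets $D_k^\up$ by \cref{lem:threshold}. Otherwise $x_j<z_k\leq t_i<z_l$, and thus $x_k<x_l$.

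In this last case $f_l$ is finite on $[x_j,z_l]$. The function $f_k$ is finite at $z_k$ and its domain starts further left than that of $f_l$, so both functions are finite on $[x_j,z_k]$. Since $\ell_i$ meets $D_k^\up$, we have $f_k(z_k)\leq\ell_i(z_k)<f_l(z_k)$. Now~\eqref{eq:mono} gives $f_k(x_j)<f_l(x_j)\leq y_j$, that is, $p_j\in D_k^\up$.
\end{proof}

We split on $x_j\leq t_i$. Blocks in which this fails are easy. For each $j$ we compare $p_j$ with the lower envelope of the lines $\ell_i$, and for each $i$ we compare $\ell_i$ with the upper hull of the points $p_j$.

We split the other blocks once more, on $\max_{k\in L_i}x_k\leq x_j+r$, and discard the pairs that fail; their shortcuts end to the left of some ball. We call the remaining blocks \emph{cap blocks}. For every pair $(i,j)$ in a cap block,
\begin{equation}\label{eq:finite}
x_j-r\;\leq\; X_i\;<\;\max_{k\in L_i}x_k\;\leq\; x_j+r .
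\end{equation}
In particular, $f_k(x_j)$ is finite for all $k\in Q_i$.

\subsection{Finding partners in a cap block}

Both searches follow the usual divide-and-conquer scheme for monotone matrices~\cite{AKMSW87}. We have a sorted list of queries and a sorted list of candidates, and we find a best candidate for the median query by trying all of them. Suppose the queries on one side of the median need only this candidate and its predecessors, and those on the other side need only this candidate and its successors. Then each level of the recursion evaluates $\bigO(N)$ pairs, for a total of $\bigO(N\log N)$.

\begin{lemma}\label{lem:forJ}
In a cap block of size $N$, we can find all $j\in J$ that have a partner in $\tO(N)$ time.
\end{lemma}
\begin{proof}
Let $H_i(x)=\max_{k\in Q_i}f_k(x)$, which we evaluate by \cref{lem:queries}(a). By \cref{lem:cap}, $j$ has a partner exactly if $\min_{i\in I}H_i(x_j)\leq y_j$.

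If $i<i'$ and $X_i\leq X_{i'}$, then $Q_{i'}\subseteq Q_i$, and we can remove $i$. After one scan, $i<i'$ implies $X_i>X_{i'}$. Every $k\in Q_{i'}\setminus Q_i$ then has $x_k\leq X_i<x_l$ for all $l\in Q_i$.

Let $i<i'$, and let $x<x'$ be abscissae of points of $J$. Suppose $H_{i'}(x)>H_i(x)$. Then some $k\in Q_{i'}\setminus Q_i$ has $f_k(x)>f_l(x)$ for all $l\in Q_i$. By~\eqref{eq:mono}, these inequalities also hold at $x'$. Thus
\[
H_{i'}(x)>H_i(x)\quad\text{implies}\quad H_{i'}(x')>H_i(x').
\]
At the median abscissa, let $i^*$ be the largest index that attains the minimum. By the implication, indices above $i^*$ are worse than $i^*$ at all larger abscissae. By its contrapositive, indices below $i^*$ are no better than $i^*$ at all smaller abscissae. So the scheme applies.
\end{proof}

\begin{lemma}\label{lem:forI}
In a cap block of size $N$, we can find all $i\in I$ that have a partner in $\tO(N)$ time.
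\end{lemma}
\begin{proof}
Let $i_0=\min I$. We say that $k\in L_{i_0}$ \emph{excludes} $j$ if $p_j\notin D_k^\up$. Let $\tau(j,X)$ be the largest $k\in L_{i_0}$ with $x_k>X$ that excludes $j$, or $0$ if there is none. We evaluate it by \cref{lem:queries}(b). By \cref{lem:cap}, $i$ has a partner exactly if $\min_{j\in J}\tau(j,X_i)<i$. Our queries are the values $X_i$, and our candidates are the indices $j$, sorted by $x_j$.

Put $u_j(\xi)=y_j-f(x_j-\xi)$. Then $k$ excludes $j$ exactly if $y_k>u_j(x_k)$. By~\eqref{eq:finite}, all functions $u_j$ are finite on the interval from $\min_iX_i$ to $\max_{k\in L_{i_0}}x_k$. We use two facts about them on this interval.
\begin{enumerate}[(i)]
\item If $x_j\leq x_{j'}$, then $u_j-u_{j'}$ is non-increasing. This follows from the convexity of $f$.
\item If $X'<X$, $\tau(j,X)\leq\tau(j',X)$, and $u_j\geq u_{j'}$ on $[X',X]$, then $\tau(j,X')\leq\tau(j',X')$. Indeed, every $k$ with $X'<x_k\leq X$ that excludes $j$ also excludes $j'$.
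\end{enumerate}
For the median query $X$, choose $j^*$ to minimize $\tau(j^*,X)$, breaking ties in favor of the largest value $u_{j^*}(X)$.

First let $X'<X$ and $x_j\geq x_{j^*}$. We claim that $u_{j^*}(X)\geq u_j(X)$. If $\tau(j,X)=\tau(j^*,X)$, this is our tie-breaking rule. Otherwise $k=\tau(j,X)$ excludes $j$ but not $j^*$. Then $u_{j^*}(x_k)>u_j(x_k)$ with $x_k>X$, and the claim follows from~(i). By~(i) again, $u_{j^*}\geq u_j$ on $[X',X]$. So $\tau(j^*,X')\leq\tau(j,X')$ by~(ii).

Next let $X'>X$ and $x_j\leq x_{j^*}$, and suppose that $\tau(j,X')<\tau(j^*,X')$. Then $k=\tau(j^*,X')$ excludes $j^*$ but not $j$, so $u_j(x_k)>u_{j^*}(x_k)$ with $x_k>X'$. By~(i), $u_j>u_{j^*}$ on $[X,X']$. By~(ii), $\tau(j,X)\leq\tau(j^*,X)$. Together with $u_j(X)>u_{j^*}(X)$, this contradicts the choice of $j^*$.

Hence smaller queries need only $j^*$ and its predecessors, and larger queries need only $j^*$ and its successors. The scheme applies.
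\end{proof}

\subsection{The exact algorithm}
\label{sub:exact}

It remains to take the weights into account and to combine the steps.

\exactthm*
\begin{proof}
We build the data structure of \cref{lem:queries} for each of the constantly many rotations and reflections of $P$, and run the recursion of \cref{sec:outline}. Consider a propagation step on $N$ indices.

A shortcut with $p_i=p_j$ is valid exactly if $p_i$ lies in all balls of $L_i$ and $p_j$ lies in all balls of $R_j$. We test this for each index with \cref{lem:queries}(b), and group equal points by sorting. This handles all such shortcuts in $\tO(N)$ time.

For the other shortcuts, \cref{lem:one} yields blocks of total size $\tO(N)$ that contain all valid pairs. In each block, validity is equivalent to a single condition. Take any sub-block $I\times J$ of such a block. By \cref{lem:cap,lem:forJ,lem:forI} and symmetry, we can find all $j\in J$ that form a valid pair with some $i\in I$ in $\tO(|I|+|J|)$ time.

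To find a lightest such $i$, we divide $I$ into a lighter and a heavier half, and run this test on the lighter half. The indices $j$ that pass recurse with the lighter half, and the others with the heavier half. When one index $i$ is left, a last test tells which $j$ form a valid pair with it. The sub-blocks on each level of this recursion share no indices, so it costs one more logarithmic factor.

Each $j$ finally takes the best result over all blocks that contain it. The propagation step takes $\tO(N)$ time, and the whole algorithm $\tO(n)$ time.
\end{proof}

Binary search extends the result to the version in which the size is prescribed.

\begin{corollary}
Given $k\geq2$ and a curve with $n$ vertices in $\{0,\dots,U\}^2$, where $U\geq2$, we can compute a simplification with at most $k$ vertices and minimum Euclidean Hausdorff error in $\tO(n\log U)$ time.
\end{corollary}
\begin{proof}
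Every squared error is a fraction in $[0,2U^2]$ with denominator at most $2U^2$. Distinct values differ by at least $1/(4U^4)$. After $\bigO(\log U)$ bisection steps on $\delta^2$, the simplification returned for the upper end of the interval is optimal.
\end{proof}

\section{Approximate simplification in any dimension}
\label{sec:approx}

We now fix $d\geq2$, the Euclidean norm, and either the Hausdorff or the Fr\'echet error. Let $\delta>0$, $\eps\in(0,1]$, and $\eta=\eps\delta/6$. We define a set of \emph{accepted} shortcuts that lies between those of error at most $\delta$ and those of error at most $(1+\eps)\delta$. We then run the recursion of \cref{sec:outline} on the accepted shortcuts. Grids of candidate points near input vertices have been used before~\cite{CHJ25,DH13}; here they serve to decouple the two ends of a shortcut.

\subsection{Snapping shortcuts to anchors}

Fix a propagation step and translate $p_m$ to the origin. We treat each of the $2d$ directed coordinate axes separately. Write $p_k=(t_k,y_k)$, where $t_k\in\R$ is the coordinate along the chosen axis and $y_k\in\R^{d-1}$. Every shortcut satisfies $t_j-t_i\geq\|y_j-y_i\|_\infty$ for some axis. It then lies on a line
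\[
\ell_{b,v}(t)=(t,b+tv),\qquad\|v\|_\infty\leq1 .
\]
If its error is at most $\delta$, then it passes within distance $\delta$ of the origin, and so $\|b\|_\infty\leq2\delta$. The cube $\{0\}\times[-2\delta,2\delta]^{d-1}$ is thus a short separator. We place $\bigO(\eps^{1-d})$ anchors on it, such that each of its points is within distance $\eta$ of an anchor.

Fix an anchor $(0,a)$. We round the direction $v\in V=[-2,2)^{d-1}$ with a precision that depends on the vertex. Let $\rho_k$ be the maximum of $\delta$ and the values $|t_l|$, where $l\in L_k$ if $k\leq m$ and $l\in R_k$ otherwise. Let $e_k$ be the largest integer power of two with $3\sqrt d\,\rho_ke_k\leq\eta$. Let $v_k$ be $v$ with every coordinate rounded down to a multiple of $e_k$. Then
\begin{equation}\label{eq:round}
\|\ell_{a,v}(t)-\ell_{a,v_k}(t)\|\leq\eta\qquad\text{whenever }|t-t_k|\leq2\delta .
\end{equation}
We replace each vertex by the interval
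\[
T_k(v)=\{t\mid\|p_k-\ell_{a,v_k}(t)\|\leq\delta+2\eta\}\subseteq[t_k-2\delta,\,t_k+2\delta].
\]
The shortcut $(i,j)$ is \emph{accepted} if the following hold for some axis, anchor, and $v\in V$.
\begin{enumerate}[({A}1)]
\item $\|p_k-\ell_{a,v_k}(t_k)\|\leq2\eta$ for $k=i$ and $k=j$.
\item There are values $s_k\in T_k(v)$ with $t_i\leq s_k\leq t_j$, for $k=i,\dots,j$. For the Fr\'echet error, these values must also be non-decreasing.
\end{enumerate}

\begin{lemma}\label{lem:accept}
Every shortcut of error at most $\delta$ is accepted. Every accepted shortcut has error at most $(1+\eps)\delta$.
\end{lemma}
\begin{proof}
Suppose the error is at most $\delta$. Take the line $\ell_{b,v}$ described above and an anchor with $\|a-b\|\leq\eta$. Each $p_k$ is within distance $\delta$ of a point $\ell_{b,v}(s_k)$ of the shortcut, and for the Fr\'echet error we can choose these points in order. Replacing $b$ by $a$ and $v$ by $v_k$ moves that point by at most $2\eta$, by~\eqref{eq:round}. This gives (A2), and the same argument for the endpoints gives (A1).

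Suppose $(i,j)$ is accepted. By~\eqref{eq:round}, $p_i$ and $p_j$ are within distance $3\eta$ of $\ell_{a,v}(t_i)$ and $\ell_{a,v}(t_j)$, and $p_k$ is within distance $\delta+3\eta$ of $\ell_{a,v}(s_k)$. Let $q_k$ divide the shortcut in the ratio in which $s_k$ divides $[t_i,t_j]$, with $q_k=p_i$ if $t_i=t_j$. By convexity, $q_k$ is within distance $3\eta$ of $\ell_{a,v}(s_k)$. Hence $\|p_k-q_k\|\leq\delta+6\eta=(1+\eps)\delta$.

For the Fr\'echet error, the points $q_k$ are in order, and they remain so when we reset $q_i=p_i$ and $q_j=p_j$. Interpolating linearly between the pairs $(p_k,q_k)$ gives a matching with the same bound.
\end{proof}

\subsection{Propagating through the anchors}

The \emph{cells} of $k$ are the half-open grid cubes of side $e_k$ that partition $V$. For $k\in L_i$, the side $e_k$ is a multiple of $e_i$, so $T_k(v)$ is constant on every cell of $i$. A cell of $i$ is \emph{live} if all intervals $T_k(v)$ with $k\in L_i$ are non-empty on it. We define live cells of $j$ in the same way, using $R_j$.

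\begin{lemma}\label{lem:live}
For a fixed axis and anchor, the live cells of an index are among $\bigO(\eps^{1-d})$ cells that can be listed in $\bigO(\eps^{1-d})$ time.
\end{lemma}
\begin{proof}
Consider an index $i\leq m$; the other side is symmetric. We have $e_i=\Theta(\eps\delta/\rho_i)$. If $\rho_i=\delta$, we list all cells. Otherwise let $l\in L_i$ have $|t_l|=\rho_i$. Take $v$ in a live cell and $t\in T_l(v)$. By~\eqref{eq:round}, $\|y_l-a-tv\|_\infty\leq\delta+3\eta\leq2\delta$. Since $|t-t_l|\leq2\delta$ and $\|v\|_\infty\leq2$, we get $\|y_l-a-t_lv\|_\infty\leq6\delta$. So $v$ lies in a known cube of side $12\delta/\rho_i$, which meets $\bigO(\eps^{1-d})$ cells.
\end{proof}

\begin{theorem}\label{thm:approx}
Let $P$ be a curve with $n$ vertices in $\R^d$, for fixed $d\geq2$, and let $\delta>0$ and $\eps\in(0,1]$. For the Hausdorff error and for the Fr\'echet error, we can compute in $\bigO(\eps^{2-2d}\,n\log^{2d+1}(n/\eps))$ time a simplification of error at most $(1+\eps)\delta$ that is no larger than any simplification of error at most $\delta$.
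\end{theorem}
\begin{proof}
By \cref{lem:accept}, a shortest path of accepted shortcuts has both properties. Consider a propagation step on $N$ indices, and fix an axis and an anchor.

Condition (A2) holds exactly if $t_i\leq t_j$, all intervals are non-empty, $\min T_k\leq t_j$ and $t_i\leq\max T_k$ for all $k$, and, for the Fr\'echet error, $\min T_k\leq\max T_l$ for all $k<l$. To see that these inequalities suffice in the Fr\'echet case, let $s_k$ be the maximum of $t_i$ and the values $\min T_l$ with $i\leq l\leq k$.

We process $i=m,m-1,\dots$ in turn. For every live cell of $i$ we store the largest left endpoint and the smallest right endpoint of the intervals of $L_i$, and whether $\min T_k\leq\max T_l$ for all $k<l$ in $L_i$. For each cell listed by \cref{lem:live}, we obtain this information from $T_i$ and the cell of $i+1$ that contains it, which we look up by binary search. We process the second half symmetrically.

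An \emph{item} is an index together with a live cell on which its part of (A1) holds, as do all of the above inequalities that involve only its own side. There are $N'=\bigO(\eps^{1-d}N)$ items. For items of $i$ and $j$, put
\[
A=\max\Bigl\{t_i,\ \max_{k\in L_i}\min T_k\Bigr\}\qquad\text{and}\qquad B=\min\Bigl\{t_j,\ \min_{k\in R_j}\max T_k\Bigr\}.
\]
The remaining inequalities are $A\leq t_j$ and $t_i\leq B$ for the Hausdorff error, and $A\leq B$ for the Fr\'echet error. The pair $(i,j)$ is accepted for this axis and anchor exactly if it has two items that satisfy them and whose cells intersect.

Intersection of two cells amounts to $2(d-1)$ comparisons, so we have at most $2d$ comparisons in total. We apply \cref{lem:split} to the items once for each comparison. In every block that satisfies all of them, we pass the least weight from the first side to all items of the second. This takes $\bigO(N'\log^{2d}N')$ time. Summing over the $\bigO(\eps^{1-d})$ anchors and the $\bigO(\log n)$ levels of the recursion proves the bound.
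\end{proof}

\section{Conclusion}

We showed that planar curves can be simplified optimally in near-linear time under the Hausdorff and uniform errors. The exponent of the logarithm in \cref{thm:exact} is large, because every split contributes a factor, and we made no attempt to reduce it. A practical algorithm would need to merge several of these splits.

For the Fr\'echet error, and in three or more dimensions, our algorithm has to relax the tolerance by a factor $1+\eps$. The Fr\'echet error adds ordering constraints between the balls of $L_i$ and those of $R_j$, which our four conditions do not capture. We leave open whether these cases have exact near-linear time algorithms.

\end{document}
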